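\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\ve}{\varepsilon}

\title{Extensivity of the energy of inclined falling films in dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Kuramoto--Sivashinsky equation for a liquid film
flowing down an inclined plane, on periodic boxes of any size. We prove that the
time-averaged energy per unit area is bounded independently of both periods, and
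that the dimension of the attractor is comparable to the area. The proof rests on
a singularly weighted energy, which recovers a minimum principle at large
amplitude from the energy inequality alone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Long waves of small amplitude on a film flowing down a plane are described by the
Topper--Kawahara equation \cite{TK,FI}
\begin{equation}\label{film}
u_t+uu_x+\cL u=0,\qquad
\cL=\partial_x^2-\kappa\,\partial_y^2+\delta\,\Delta\partial_x+\Delta^2 .
\end{equation}
Here $u(x,y,t)$ is the deviation of the thickness from that of the flat film, $x$
is the direction of the flow, and $\delta\in\R$ measures dispersion. The
parameter $\kappa$ is positive when the liquid lies on top of an inclined plane.
It vanishes for a vertical wall, a case that goes back to \cite{Ne}. We work on
$\T=(\R/L_1\mathbb Z)\times(\R/L_2\mathbb Z)$, write $\langle\cdot\rangle$ for
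the average over $\T$, and assume $\langle u\rangle=0$.

The energy balance is
\begin{equation}\label{energy}
\frac12\frac d{dt}\langle u^2\rangle+\langle|\Delta u|^2\rangle
+\kappa\langle u_y^2\rangle=\langle u_x^2\rangle .
\end{equation}
It allows exponential growth, and it does not see the nonlinearity that stops this
growth. The saturated state is nevertheless expected to be \emph{extensive}: its
energy and its number of degrees of freedom should both be proportional to the
area $L_1L_2$.

The question can be read on the primitive $h$ of $u$. If $u=h_x$, then, after
adding a suitable function of $(y,t)$ to $h$,
\begin{equation}\label{height}
h_t+\tfrac12h_x^2+\cL h=0,\qquad
\frac d{dt}\langle h\rangle=-\frac12\langle u^2\rangle .
\end{equation}
The mean energy is thus twice the speed at which $h$ sinks. If $\cL$ had a minimum
principle, this speed would be zero. We show that for every $\kappa>0$ enough of
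that principle survives to bound the speed uniformly in $L_1$ and $L_2$.

We first recall the known bounds. We then describe the equation that governs large
solutions, and state the result.

\subsection{The Known Bounds}

Solutions that do not depend on $y$ solve, for $\delta=0$, the one-dimensional
Kuramoto--Sivashinsky equation with period $L=L_1$. In that case the background
flow method \cite{NST,Go,CEES,BG} gives $\langle u^2\rangle\le CL^2$ for large
times. Giacomelli and Otto \cite{GO} improved this to $o(L^2)$ by comparing large
solutions with entropy solutions of the Burgers equation. Otto \cite{Ot} and
Goldman, Josien and Otto \cite{GJO} bounded the space-time averages of $u_x^2$ and
$u_{xx}^2$ by powers of $\log L$, and that of $u^2$ by $L^{2/3+}$. Among recent
preprints, \cite{IKX} obtains $\langle u^2\rangle\le CL^{2/3}$, and \cite{LKQZ}
gives polylogarithmic velocity bounds on the line. A bound on the space-time
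average of $u^2$ that does not depend on $L$ is conjectured in \cite{GJO}.

Much less is known for \eqref{film}. Pinto \cite{Pi} constructed a
finite-dimensional attractor for $\kappa=\delta=0$. See also \cite{De}, and
\cite{HG} for a nonlocal variant. To our knowledge, all available bounds on the
energy per unit area grow like a power of the size of the box. On the other hand,
the computations of Tomlin, Kalogirou and Papageorgiou \cite{TKP}, made for the
vertical film, show a finite energy density in large boxes.

\subsection{Large Amplitudes: Burgers with Transverse Diffusion}

At large amplitude and over long times, \eqref{height} formally reduces, after
rescaling, to
\begin{equation}\label{limit}
h_t+\tfrac12h_x^2=h_{yy}.
\end{equation}
Viscosity solutions of \eqref{limit} obey a minimum principle. However, the only
entropy inequality that \eqref{film} passes on to the limit is the one for $u^2$.

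Without the variable $y$, one entropy is known to be enough \cite{Pa,DOW}. The
proof of De Lellis, Otto and Westdickenberg localizes the energy in sublevel sets
of $h$. Transverse diffusion obstructs this, since its contribution to the
derivative of $\int F(h)u^2$, with $F>0$, is a nonpositive quadratic form only
when $1/F$ is concave. We use the extreme admissible weight. For a smooth positive
periodic solution of \eqref{limit},
\begin{equation}\label{fisher}
\frac d{dt}\int\frac{u^2}{2h}
=-\frac1{12}\int\frac{u^4}{h^2}-\int\frac1h\Big(u_y-\frac{uh_y}h\Big)^2 .
\end{equation}
With shocks, the energy inequality turns \eqref{fisher} into an inequality in the
right direction. The weight $h^{-2}$ is not singular enough to forbid a single
zero of $h$. It does forbid the minimum of $h$ from crossing a whole range of
levels, and this is what we need.

\subsection{Main Result}

Equation \eqref{film} has a global attractor $\cA$ in the space $L^2_0(\T)$ of
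functions with zero mean (Lemma \ref{attractor}).

\begin{theorem}\label{main}
Let $\kappa>0$ and $\delta\in\R$. There is a constant $C=C(\kappa,\delta)$ such
that, for all $L_1,L_2>0$, every solution of \eqref{film} with data in $L^2_0(\T)$
satisfies
\begin{equation}\label{extensive}
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau
\big\langle u^2+|\nabla u|^2+|\Delta u|^2\big\rangle\,dt\le C .
\end{equation}
If $L_1\ge8\pi$ and $L_2\ge1$, the Hausdorff and fractal dimensions of $\cA$ satisfy
\begin{equation}\label{dimension}
C^{-1}L_1L_2\le\dim_H\cA\le\dim_F\cA\le C\,L_1L_2 .
\end{equation}
\end{theorem}

\begin{remark}
There is no assumption on the size or the symmetry of the data, and $\kappa$ may
be arbitrarily small. The constant comes from a compactness argument and is not
explicit. The theorem does not cover the vertical film $\kappa=0$, and it says
nothing about $\langle u^2\rangle$ at individual times. For $\kappa<0$ and large
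$L_2$ it is false, because there are exponentially growing solutions independent
of $x$. Solutions independent of $y$ are covered, so the theorem contains the
corresponding one-dimensional bound.
\end{remark}

Section \ref{sec2} turns \eqref{fisher} into a Liouville theorem for
\eqref{limit}. Section \ref{sec3} justifies the limit from \eqref{height} to
\eqref{limit}. The time scale must be long, so that $\kappa\partial_y^2$ dominates
$\partial_y^4$, and we have to show that the instability remains negligible for
that long. The tool is the interaction functional $\int hu^2$. It is a
quantitative form of the div-curl lemma \cite{Ta}, related to Bony's functional
\cite{Bo}, and it is used in one dimension in \cite{DOW,GO}; see also
\cite{GP,GJO}. Section \ref{sec4} concludes by a compactness argument in the
spirit of \cite{AL}.

\section{A Singular Weighted Energy for the Limit Equation}\label{sec2}

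\subsection{Basic Definitions}

Let $\Omega=\R^2\times(-\infty,0)$. Points of $\Omega$ are written $Z=(x,y,t)$.

\begin{definition}\label{def}
An \emph{entropy solution} is a locally H\"older continuous function $h$ on
$\Omega$ such that $u=h_x\in L^4_{loc}$ and $h_t,h_{yy},u_y\in L^2_{loc}$, which
satisfies \eqref{limit} almost everywhere and
\begin{equation}\label{entropy}
\partial_t\frac{u^2}2+\partial_x\frac{u^3}3-\partial_y(uu_y)+u_y^2\le0
\qquad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{definition}

By interpolation, such a function also has $h_y\in L^4_{loc}$. Given a smooth
function $\varphi$, we set
\[
g=h-\varphi,\qquad v=\varphi_x,\qquad w=g_x=u-v,\qquad
c=\varphi_{yy}-\varphi_t-\tfrac12\varphi_x^2 .
\]
Then
\begin{equation}\label{eqg}
g_t+vw+\tfrac12w^2-g_{yy}=c .
\end{equation}
We expand $w^2=u^2-2uv+v^2$, and use \eqref{entropy} together with the equation
$u_t+(u^2/2)_x=u_{yy}$ multiplied by the smooth function $v$. This gives
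\begin{equation}\label{relative}
\partial_t\frac{w^2}2+\partial_x\Big(\frac{w^3}3+v\frac{w^2}2\Big)
-\partial_y(ww_y)+w_y^2\le c_xw-\frac12v_xw^2 .
\end{equation}

\subsection{Dissipation Properties}

In the local form of \eqref{fisher}, the level from which $g$ is measured may move
downwards at any speed.

\begin{proposition}\label{weighted}
Let $h$ be an entropy solution and $U\Subset\Omega$ an open cylinder on which
$c\ge c_0>0$. Let $0\le\chi\in C_c^\infty(U)$ and $d>0$. There is a constant $C$
such that
\[
\int_U\chi\,\frac{w^4}{G^2}\le C,\qquad G=g-m(t),
\]
for every Lipschitz nonincreasing function $m$ for which $G>0$ on $\overline U$
and $G\ge d$ on the support of $\nabla_{x,y,t}\chi$.
\end{proposition}

\begin{proof}
Let $F=1/G$. This function is continuous, with $F_t\in L^2$ and $F_x,F_y\in L^4$.
By mollification, $\chi F$ is therefore an admissible test function in
\eqref{relative}. The terms that contain a derivative of $\chi$ are bounded
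independently of $m$, because $G\ge d$ there. Hence
\[
-C\le\int\chi\Big[F_t\frac{w^2}2+F_x\Big(\frac{w^3}3+v\frac{w^2}2\Big)
-F_yww_y-Fw_y^2+F\Big(c_xw-\frac12v_xw^2\Big)\Big].
\]
By \eqref{eqg}, the first two terms in the bracket add up to
\[
-\frac1{G^2}\Big(\frac{w^4}{12}+(c-m')\frac{w^2}2+g_{yy}\frac{w^2}2\Big).
\]
We integrate the term with $g_{yy}$ by parts in $y$. Up to another bounded term
containing $\chi_y$, all the terms with $y$-derivatives then combine into
$-G^{-1}(w_y-wg_y/G)^2\le0$. Since $m'\le0$,
\[
\int\chi\Big(\frac{w^4}{12G^2}+\frac{c_0w^2}{2G^2}\Big)
\le C+C\int\chi\Big(\frac{|w|}G+\frac{w^2}G\Big).
\]
Young's inequality absorbs the last integral, up to a constant.
\end{proof}

\subsection{The Connection with Viscosity Solutions}

\begin{proposition}\label{super}
Let $h$ be an entropy solution and $\varphi$ a smooth function. If $h-\varphi$ has
a local minimum at $Z_0\in\Omega$, then
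$\varphi_t+\frac12\varphi_x^2-\varphi_{yy}\ge0$ at $Z_0$.
\end{proposition}

\begin{proof}
Suppose that $c(Z_0)>0$. We subtract $|Z-Z_0|^4$ and a constant from $\varphi$, and
choose a small cylinder $U$ around $Z_0$. We may then assume that $c\ge c_0>0$ and
$g\ge0$ on $\overline U$, and that $g$ vanishes only at $Z_0$. Take
$0\le\chi\in C_c^\infty(U)$ equal to $1$ near $Z_0$. Take $d>0$ so small that
$\{g\le2d\}$ is a compact subset of the interior of $\{\chi=1\}$. Let $\gamma$ be a
H\"older exponent of $g$ on $\overline U$.

\medskip
\noindent\textbf{Step 1: A level that is crossed at low cost.}
Let $\lambda=d/n$ with $n$ a large integer, and $\mu_k=d-k\lambda$ for
$0\le k\le n$. Let $t_k$ be the first time at which the spatial minimum of $g$ in
$\overline U$ equals $\mu_k$. Define $m(t_k)=\mu_k-2\lambda$, with $m$ affine
between these times and constant before $t_0$ and after $t_n$. Then $G\ge\lambda$
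on $\overline U$, and $G\ge d$ on the support of $\nabla\chi$. Moreover
$G\le3\lambda$ on the disjoint sets
\[
E_k=\{t_k<t<t_{k+1},\ g<\mu_k\}.
\]
Proposition \ref{weighted} gives $\sum_{k<n}\int_{E_k}w^4\le C\lambda^2$. So there
is an index $k$ with
\begin{equation}\label{cheap}
I:=\int_{E_k}w^4\le C\lambda^3 .
\end{equation}

\medskip
\noindent\textbf{Step 2: The crossing cannot be so cheap.}
We use De Giorgi's truncations. Fix an integer $p>6/\gamma$. For $0\le i\le p$ and
$t_k\le t\le t_{k+1}$, let
\[
f_i=\Big(\mu_k-\frac{i\lambda}{2p}-g\Big)_+,
\]
and let $V_i$ be the space-time measure of $\{f_i>0\}$. The function $f_i$ has
compact support in space, vanishes at $t=t_k$, and is at most $\lambda$.
Multiplying \eqref{eqg} by $-f_i$ and using $c\ge0$, we get
\[
\frac12\frac d{dt}\int f_i^2+\int(\partial_yf_i)^2
\le\frac12\int f_iw^2+\frac12\int v_xf_i^2 .
\]
The inequalities of Gronwall and Cauchy--Schwarz yield
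\[
\sup_t\int f_i^2+\iint(\partial_yf_i)^2\le C\lambda(IV_i)^{1/2},\qquad
\iint(\partial_xf_i)^2\le(IV_i)^{1/2}.
\]
By Ladyzhenskaya's inequality
$\|f\|_4^4\le4\|f\|_2^2\|f_x\|_2\|f_y\|_2$ in the plane,
\[
\Big(\frac\lambda{2p}\Big)^4V_{i+1}\le\iint f_i^4\le C\lambda^{3/2}IV_i .
\]
With \eqref{cheap} this gives $V_{i+1}\le C_p\lambda^{1/2}V_i$, and so
$V_p\le C_p\lambda^{p/2}$.

On the other hand, $g=\mu_k-\lambda$ at some point at time $t_{k+1}$. By H\"older
continuity, $g<\mu_k-\lambda/2$ on a half-ball of radius $\lambda^{1/\gamma}/C$
that lies in the past of this point. The half-ball is contained in $\{t>t_k\}$,
since $g\ge\mu_k$ for $t\le t_k$. Thus $V_p\ge\lambda^{3/\gamma}/C$, which is a
contradiction for large $n$.
\end{proof}

We deduce a Liouville theorem. Its first step is a gradient estimate of Hamilton's
type \cite{Ha}, proved by doubling the variable $x$ as in \cite{CIL}.

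\begin{theorem}\label{liouville}
Let $h$ be an entropy solution such that
$0\le h\le C(1+|x|^a+|y|^b+|t|^b)$ for some $0<a<2$ and $b>0$. Then $h$ is constant.
\end{theorem}

\begin{proof}
Fix $s<0$ and $\theta>1$, and choose $B>0$ with
$\frac1{4B}+\frac1{2\theta}<\frac12$. We claim that
\begin{equation}\label{hamilton}
h(x,y,t)\le\theta\,h(x',y,t)+\frac{B(x-x')^2}{t-s}\qquad\text{for }s<t<0 .
\end{equation}
Let $h^\rho$ be a mollification of $h$ at scale $\rho\le1$ that uses only earlier
times. By Jensen's inequality,
$h^\rho_t+\frac12(h^\rho_x)^2\le h^\rho_{yy}$. For $\sigma>0$ set
\[
\Pi=\sigma e^{2(t-s)}(x^2+\cosh y)+\frac\sigma{|t|},\qquad
\Psi=h^\rho(x,y,t)-\theta h(x',y,t)-\frac{B(x-x')^2}{t-s}-\Pi .
\]
Suppose that $\sup\Psi>0$. On the set $\{\Psi>0\}$ the variables $x,x',y$ are
bounded and $t$ stays away from $0$, uniformly in $\rho$. Along a sequence in this
set with $t\to s$ we would have $x-x'\to0$. Since $h\ge0$, the upper limit of
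$\Psi$ would then be negative, provided $\rho$ is small. So for small $\rho$ the
supremum is attained.

At a maximum point let $\xi=2B(x-x')/(t-s)$. Then $h^\rho_x=\xi+\Pi_x$. We freeze
$x$ and apply Proposition \ref{super} in the variables $(x',y,t)$, with
$\varphi=h+\Psi/\theta$, which is smooth. We obtain
\[
0\le h^\rho_t-h^\rho_{yy}+\frac{\xi^2}{4B}+\frac{\xi^2}{2\theta}-\Pi_t+\Pi_{yy}.
\]
Consequently
\[
\Pi_t-\Pi_{yy}\le\Big(\frac1{4B}+\frac1{2\theta}\Big)\xi^2-\frac12(\xi+\Pi_x)^2
\le C_{B,\theta}\,\Pi_x^2 .
\]
The left side is at least $\sigma e^{2(t-s)}(2x^2+1)$, while
$\Pi_x^2=4\sigma^2e^{4(t-s)}x^2$. This is impossible if $\sigma$ is small in terms
of $s,B,\theta$. Hence $\Psi\le0$, and \eqref{hamilton} follows by letting
$\rho\to0$ and then $\sigma\to0$.

Now let $s\to-\infty$ and then $\theta\to1$ in \eqref{hamilton}. We find that $h$
does not depend on $x$. It is thus an ancient solution of $h_t=h_{yy}$ with
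polynomial growth, hence a polynomial. Its part of highest parabolic degree is
caloric and nonnegative for $t\le0$. If that degree were positive, this part would
vanish at the origin, and therefore identically by the heat kernel representation.
So $h$ is constant.
\end{proof}

\section{The Large Amplitude Limit}\label{sec3}

\subsection{The Rescaled Equation}

Let $1\le T\le H$. In \eqref{height} we measure $h$ in units of $H$, and $x,y,t$ in
units of $\sqrt{HT}$, $\sqrt{\kappa T}$, $T$. Put
\[
\nu=H^{-1},\quad\alpha=H^{-1/2}T^{-1/4},\quad\beta=\kappa^{-1/2}T^{-1/4},\quad
\D=(\alpha\partial_x,\beta\partial_y),\quad\Lambda=\D\cdot\D .
\]
We take $H$ and $T$ large enough that $\alpha\le\beta\le1$. With $u=h_x$, the
equation becomes
\begin{equation}\label{rescaled}
Ph=-\tfrac12u^2-q,\qquad P=\partial_t-\partial_y^2+\Lambda^2,\qquad
q=\nu u_x+\delta\sqrt\nu\,\Lambda u .
\end{equation}
This section is devoted to the following result.

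\begin{theorem}\label{compact}
There is an absolute constant $\ve\in(0,1)$ with the following property. Let
$H_n\to\infty$ and $T_n=H_n^\ve$. Let $h_n$ be smooth solutions of the
corresponding equations \eqref{rescaled} on $\overline\Omega$, bounded uniformly in
$n$ on each compact set. Then a subsequence converges, locally uniformly on
$\overline\Omega$, to an entropy solution.
\end{theorem}

Let $Q_R=[-R,R]^2\times[-R,0]$, with $R\ge1$. All solutions below satisfy
$|h|\le M(R)$ on $Q_R$, for a fixed function $M$. Constants $C$ may depend on
$\kappa,\delta,R,M$, but not on $H$ or $T$. The letter $N$ stands for absolute
exponents. When radii $R\le r<\rho\le R+1$ are given, $A\lesssim B$ means
$A\le C(\rho-r)^{-N}B$. A \emph{cutoff} is a smooth function $0\le\chi\le1$ that
equals $1$ on $Q_r$ and vanishes on $\overline\Omega\setminus Q_{(r+\rho)/2}$, with
$|\partial^k\chi|\lesssim1$ for $k\le4$.

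We use three standard tools. The first consists of the Gagliardo--Nirenberg
inequalities on $Q_r$:
\begin{equation}\label{GN}
\begin{aligned}
\|\D^kf\|_{8/k}&\le C\|f\|_\infty^{1-k/4}
  \big(\|f\|_\infty+\|\D^4f\|_2\big)^{k/4},\qquad k=1,2,3,\\
\|f_y\|_4&\le C\|f\|_\infty^{1/2}\big(\|f\|_\infty+\|f_{yy}\|_2\big)^{1/2},\\
\|\D f\|_{8/3}&\le C\|f\|_4^{1/2}\big(\|f\|_4+\|\D^2f\|_2\big)^{1/2}.
\end{aligned}
\end{equation}
Their constants do not depend on $\alpha,\beta$. To see this, dilate so that $\D$
becomes $\nabla$, cut the square into rectangles with sides between $1$ and $2$,
and sum the usual inequalities with H\"older's inequality.

The second tool is the linear estimate
\begin{equation}\label{linear}
\sup_t\big(\|f_y(t)\|_2+\|\Lambda f(t)\|_2\big)
+\|f_t\|_2+\|f_{yy}\|_2+\|\D^4f\|_2\le C\|Pf\|_2,
\end{equation}
valid for smooth $f$ with compact support in $\overline\Omega$. It follows by
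expanding $\|Pf\|_2^2$ in Fourier variables.

The third is the iteration lemma \cite[Lemma 6.1]{Gi}: if $\phi\ge0$ is bounded and
$\phi(r)\le\frac12\phi(\rho)+B(\rho-r)^{-N}$ for all $r_0\le r<\rho\le r_1$, then
$\phi(r_0)\le C_NB(r_1-r_0)^{-N}$.

\subsection{The Interaction Estimate}

Let $K(r)$ be the smallest $K\ge1$ such that, with norms taken on $Q_r$,
\[
\|u\|_4\le K,\qquad
\sup_t\|u(t)\|_2+\|u_y\|_2+\|\D^2u\|_2\le K^{7/4}.
\]
The energy injected by the instability is $J(r)^2$, where
$J(r)=\sqrt\nu\,\|u_x\|_{L^2(Q_r)}$. Since $\sqrt\nu=T^{1/4}\alpha$ and
$T\le1/\nu$, the inequalities \eqref{GN} give, on $Q_r$ and with $K=K(r)$,
\begin{equation}\label{crude}
\|\D u\|_{8/3}\le CK^{11/8},\qquad J\le CT^{1/4}K^{11/8},\qquad
\|q\|_2\le C\nu^{1/4}K^{7/4}.
\end{equation}
For a smooth weight $W$ with compact support in space, \eqref{rescaled} implies
\begin{equation}\label{identity}
\frac d{dt}\int W\frac{u^2}2=\int\Big[W_t\frac{u^2}2+W_x\frac{u^3}3
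-(Wu)_yu_y-\Lambda(Wu)\Lambda u+(Wu)_xq\Big].
\end{equation}

\begin{lemma}\label{interaction}
Let $h,\tilde h$ be two solutions of \eqref{rescaled}, and
$\omega=\sup_{Q_\rho}|h-\tilde h|$. Suppose that both satisfy $K(\rho)\le K$ and
$J(\rho)\le jK^{11/8}$, with $j\ge1$. Then
\[
\int_{Q_r}(u-\tilde u)^4\lesssim j^2(\omega+\nu)^{1/4}K^{15/4}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff. The commutator $[P,\chi]f$ involves only $f$, $f_y$ and
$\D^kf$ with $k\le3$. By \eqref{GN}, with norms on $Q_{(r+\rho)/2}$,
\begin{equation}\label{comm}
\|[P,\chi]f\|_2\lesssim\|f\|_\infty^{1/4}
\big(\|f\|_\infty+\|f_{yy}\|_2+\|\D^4f\|_2\big)^{3/4}.
\end{equation}
On $Q_\rho$ we have $\|Ph\|_2\le CK^2$. We apply \eqref{linear} and \eqref{comm} to
$h$ with cutoffs between intermediate radii, and then use Young's inequality and
the iteration lemma. This gives $\|h_{yy}\|_2+\|\D^4h\|_2\lesssim K^2$ on
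$Q_{(r+\rho)/2}$, and likewise for $\tilde h$. It follows that
\begin{equation}\label{Pchi}
\|P(\chi h)\|_2\lesssim K^2 .
\end{equation}

Set $W=\chi(h-\tilde h)$. Then
\[
W_t=W_{yy}-\Lambda^2W-\tfrac12\chi(u^2-\tilde u^2)+S,\qquad
W_x=\chi(u-\tilde u)+\chi_x(h-\tilde h),
\]
where $S=[P,\chi](h-\tilde h)-\chi(q-\tilde q)$. From \eqref{GN}, \eqref{linear},
\eqref{crude} and \eqref{comm},
\[
\|S\|_2\lesssim(\omega+\nu)^{1/4}K^{7/4},\qquad
\|W_y\|_4+\|\D^2W\|_4\lesssim\omega^{1/2}K,\qquad
\|\D W\|_8\lesssim\omega^{3/4}K^{1/2}.
\]
We write \eqref{identity} for $u$ and for $\tilde u$ with this weight, subtract,
and integrate in time up to $t=0$. The quartic terms are
\[
\chi\Big[(u-\tilde u)\frac{u^3-\tilde u^3}3-\frac{(u^2-\tilde u^2)^2}4\Big]
=\frac\chi{12}(u-\tilde u)^4 .
\]
We also integrate by parts:
\[
\int(W_{yy}-\Lambda^2W)\frac{u^2}2
=-\int W_yuu_y-\int\Lambda W\,\big(u\Lambda u+|\D u|^2\big).
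\]
Here is the list of all remaining terms for $u$, with the bounds on their integrals
given by H\"older's inequality. The terms for $\tilde u$ are the same.
\[
\begin{array}{ll}
Wu^2|_{t=0},\quad Wu_y^2,\quad W|\Lambda u|^2,\quad\chi_x(h-\tilde h)u^3
 &\lesssim\omega K^{7/2},\\[2pt]
W_yuu_y,\quad u\,\Lambda W\Lambda u,\quad|\D u|^2\Lambda W
 &\lesssim\omega^{1/2}K^{15/4},\\[2pt]
(\D W\cdot\D u)\,\Lambda u&\lesssim\omega^{3/4}K^{29/8},\\[2pt]
Su^2,\quad W_xuq&\lesssim(\omega+\nu)^{1/4}K^{15/4},\\[2pt]
Wu_xq&\lesssim\omega\,(J^2+JK^{7/4})\lesssim\omega j^2K^{25/8}.
\end{array}
\]
Since $\omega\le C$, the lemma follows.
\end{proof}

\begin{lemma}\label{bounds}
One always has $K(R)\le CT^4$. If $J(R+1)\le C$, then $K(R)\le C$.
\end{lemma}

\begin{proof}
Let $K=K(\rho)$. We have $J(\rho)\le jK^{11/8}$, with $j=CT^{1/4}$ in the first
case and $j=C$ in the second. Identity \eqref{identity} with $W=\chi^2$, together
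with \eqref{crude}, gives
\[
\sup_t\|\chi u(t)\|_2^2+\|\chi u_y\|_2^2+\|\chi\Lambda u\|_2^2
\lesssim K^3+K^{11/8}K^{7/4}+J^2+JK^{7/4}\lesssim j^2K^{25/8}.
\]
Also
$\|\D^2(\chi u)\|_2=\|\Lambda(\chi u)\|_2\lesssim\|\chi\Lambda u\|_2+K^{11/8}$.
Lemma \ref{interaction} with $\tilde h=0$ gives
$\int_{Q_r}u^4\lesssim j^2K^{15/4}$. Altogether
$K(r)\lesssim jK(\rho)^{15/16}$. By Young's inequality and the iteration lemma,
$K(R)\le Cj^{16}$.
\end{proof}

\subsection{Equicontinuity}

These bounds control $\nabla h$ in $L^\infty_tL^2_{x,y}$, which just fails to give
continuity. A small gain for $h_x$ on horizontal strips will be enough.

\begin{lemma}\label{holder}
Let $0<\beta\le1$ and $f\in C_c^\infty(\R^2)$. Suppose that
$\|f_y\|_2+\beta^2\|f_{yy}\|_2\le1$, and that
\[
\int_{|y-y_0|<r}f_x^2\,dx\,dy\le(r+\beta)^{1/5}
\qquad\text{for all }y_0\in\R,\ 0<r\le1 .
\]
Then $|f(X)-f(X')|\le C|X-X'|^{\gamma}$ for $|X-X'|\le\frac12$, where
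$\gamma=\frac1{60}$ and $C$ is absolute.
\end{lemma}

\begin{proof}
We have $\sup_y\int f_y^2\,dx\le2\|f_y\|_2\|f_{yy}\|_2\le2\beta^{-2}$. So on a strip
of half-width $r$, the integrals of $f_x^2$ and $f_y^2$ are at most $A_1$ and
$4A_2$, where
\[
A_1=(r+\beta)^{1/5},\qquad A_2=\min(1,r\beta^{-2}).
\]
Treating $r\ge\beta^2$ and $r\le\beta^2$ separately, one finds
$A_1A_2\le Cr^{1/10}$. Consider rectangles with half-sides
$\ell(r)=r(A_2/A_1)^{1/2}$ in $x$ and $r$ in $y$. By Poincar\'e's inequality, the
mean square oscillation of $f$ on such a rectangle is at most
\[
C\Big(\frac{\ell A_1}r+\frac{rA_2}\ell\Big)\le Cr^{1/20}.
\]
The function $\ell$ is increasing, tends to $0$ with $r$, and satisfies
$\ell(2r)\le3\ell(r)$ and $\ell(r)\ge r^{3/2}/2$. Summing over dyadic values of $r$,
we see that $f(X)$ differs by at most $Cr^{1/40}$ from the average of $f$ on the
rectangle centred at $X$. If $|X-X'|=r^{3/2}/2$, the rectangles centred at $X$ and
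$X'$ share at least a quarter of their area. Hence
$|f(X)-f(X')|\le Cr^{1/40}$.
\end{proof}

\subsection{Proof of Theorem \ref{compact}}

We drop the index $n$. Each estimate below holds for every $R$, with a constant
that depends on $R$. Let $\chi$ be a cutoff with $r=R$ and $\rho=R+1$, and let
$f=\chi h$. By \eqref{linear} and \eqref{Pchi},
\begin{equation}\label{fbound}
\sup_t\big(\|f_y(t)\|_2+\beta^2\|f_{yy}(t)\|_2\big)+\|f_t\|_2+\|f_{yy}\|_2
\le CK(R+1)^2 .
\end{equation}

\medskip
\noindent\textbf{Step 1: The instability is negligible.}
In this step we allow polynomial losses in $T$. By Lemma \ref{bounds} and
\eqref{fbound}, and since $\beta^{-1}\le CT^{1/4}$, Lemma \ref{holder} applies to
$f(t)/(CT^N)$. Thus, for $0<\theta\le\frac12$,
\[
|h(x+\theta\alpha,y,t)-h(x,y,t)|\le CT^N\alpha^\gamma\le CT^N\nu^{\gamma/2}
\quad\text{on }Q_R .
\]
We apply Lemma \ref{interaction} to $h$ and this translate, with $j=CT^{1/4}$. It
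gives
\[
\|u(\cdot+\theta\alpha,\cdot,\cdot)-u\|_{L^2(Q_R)}\le CT^N\nu^{\gamma/32}.
\]
By Taylor's formula,
\[
\|\alpha u_x\|_{L^2(Q_R)}\le C\theta^{-1}T^N\nu^{\gamma/32}
+\theta\,\|\alpha^2u_{xx}\|_{L^2(Q_{R+1})}.
\]
With $\theta=\nu^{\gamma/64}/2$ we obtain $J(R)\le CT^{N_0}\nu^{\gamma/64}$, where
the exponent $N_0$ is absolute. We now fix
\[
\ve=\frac{\gamma}{64(N_0+1)} .
\]
Then $\nu^{\gamma/64}=T^{-N_0-1}$, so that $J(R)\le C\beta$. By Lemma
\ref{bounds}, $K(R)\le C$ for every $R$.

\medskip
\noindent\textbf{Step 2: The local energy inequality.}
We now have $\|q\|_2\le C\sqrt\nu\le C\beta$ and $\int|u_xq|\le C\beta$ on each
$Q_R$. Let $\zeta\ge0$ be smooth for $t\le t_0$ and supported in $Q_{R+1}$. Write
$\|\zeta\|_*$ for the supremum over $t\le t_0$ of its spatial $C^2$ norm. In
\eqref{identity} with $W=\zeta$, we discard $-\zeta|\Lambda u|^2$, and we note that
$|\D\zeta|+|\Lambda\zeta|\le C\beta\|\zeta\|_*$. This gives
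\begin{equation}\label{LE}
\int\zeta\frac{u^2}2\Big|_{t=t_0}+\iint_{t\le t_0}\zeta u_y^2
\le\iint_{t\le t_0}\Big[(\zeta_t+\zeta_{yy})\frac{u^2}2+\zeta_x\frac{u^3}3\Big]
+C\beta\|\zeta\|_* .
\end{equation}

\medskip
\noindent\textbf{Step 3: A uniform modulus of continuity.}
Let $\Gamma$ be the one-dimensional heat kernel at the point $y-y_0$ and the time
$r^2+t_0-t$, where now $0<r\le1$. It solves $\Gamma_t+\Gamma_{yy}=0$. On
$Q_{R+1}\cap\{t\le t_0\}$,
\[
\|\Gamma\|_2+\|\Gamma\|_4+\|\Gamma_y\|_2\le Cr^{-1/2},\qquad
\|\chi\Gamma\|_*\le Cr^{-3}.
\]
We take $\zeta=\chi\Gamma$ in \eqref{LE} and use $\|u\|_4\le C$. Since
$\Gamma\ge1/(Cr)$ for $t=t_0$ and $|y-y_0|<r$,
\[
\int_{|y-y_0|<r}\chi u^2\Big|_{t=t_0}\le C\big(r^{1/2}+\beta r^{-2}\big).
\]
The left side increases with $r$. Replacing $r$ by $\max(r,\beta^{2/5})$, we bound
it by $C(r+\beta)^{1/5}$. Together with \eqref{fbound}, this allows us to apply
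Lemma \ref{holder} to $f(t_0)/C$. So $f$ is H\"older continuous in space, uniformly
in $t_0$ and $n$. Averaging over discs of radius $s$ and using $\|f_t\|_2\le C$,
\[
|f(X,t)-f(X,t')|\le Cs^\gamma+Cs^{-1}|t-t'|^{1/2}.
\]
Hence $h$ is uniformly H\"older continuous on $Q_R$, with some absolute exponent
$\gamma'>0$.

\medskip
\noindent\textbf{Step 4: Passing to the limit.}
A subsequence of $h_n$ converges locally uniformly on $\overline\Omega$ to a locally
H\"older function $h$. We apply Lemma \ref{interaction}, with $j=C$, to $h_n$ and
its translate by a small vector $z$ whose time component is nonpositive:
\[
\int_{Q_R}|u_n(\cdot+z)-u_n|^4\le C\big(|z|^{\gamma'}+\nu_n\big)^{1/4}.
\]
Since $\nu_n\to0$, the Kolmogorov--Riesz criterion shows that $u_n\to h_x$ in
$L^4_{loc}(\Omega)$. The $L^2_{loc}$ bounds on $\partial_th_n$, $\partial_y^2h_n$
and $\partial_yu_n$ pass to the limit. The terms $\Lambda^2h_n$ and $q_n$ tend to
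zero in distributions, which gives \eqref{limit}. Finally \eqref{LE} gives
\eqref{entropy}, by weak lower semicontinuity of $\iint\zeta u_y^2$. \qed

\section{Extensivity: Proof of Theorem \ref{main}}\label{sec4}

\subsection{The Attractor}

The operator $-\cL$ generates an analytic semigroup, and $u\mapsto\partial_x(u^2)$
is a bounded quadratic map from $L^2$ to $H^{-3}$. By \eqref{energy} and the theory
of semilinear parabolic equations \cite[Chapter 3]{He}, equation \eqref{film}
defines a global semiflow on $L^2_0(\T)$. For $t>0$ the solution map is smooth, its
derivatives are bounded on bounded sets, and it sends bounded sets into bounded
sets of every $C^k$. The next lemma is known for $\kappa=\delta=0$ \cite{Pi}. We
include a short proof. Its constants depend on the periods.

\begin{lemma}\label{attractor}
The semiflow has a compact global attractor $\cA$. Every element of $\cA$ has zero
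mean in $x$ for each $y$.
\end{lemma}

\begin{proof}
Let a bar denote the mean in $x$. The function $\bar u$ solves
$\bar u_t-\kappa\bar u_{yy}+\bar u_{yyyy}=0$, so it decays exponentially. It is
therefore enough to find a bounded absorbing set \cite[Theorem I.1.1]{Te}.

Let $E=\|u\|_2^2$ and $Y=E+\|\Delta u\|_2^2$. By \eqref{energy}, $E'\le2E-Y$. Let
$\pi_n$ be the projection on the frequencies $|\xi|\le n$, and set
\[
k=\pi_n\partial_x^{-1}(u-\bar u),\qquad\Phi=\frac12\int ku^2 .
\]
Then $k_t=-\frac12\pi_n(u^2-\overline{u^2})-\cL k$, and
\[
\Phi'=\int\Big[k_t\frac{u^2}2+k_x\frac{u^3}3-ku\,\cL u\Big].
\]
The first term contributes at least $-\frac14\int u^4-C_nE^{3/2}$, and the third at
least $-C_nE^{1/2}Y$. In the second, $k_x=u-(u-\pi_nu)-\pi_n\bar u$, and
$\|u\|_6^3\|u-\pi_nu\|_2\le Cn^{-2}EY$. Hence, with $\theta=Cn^{-2}$,
\[
\Phi'\ge\frac{E^2}{24L_1L_2}-(\theta E+C_n)Y-C_n\|\bar u\|_2^4 .
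\]
The function $\Psi=\frac\theta2E^2+C_nE-\Phi$ therefore satisfies
\[
\Psi'\le2E(\theta E+C_n)-\frac{E^2}{24L_1L_2}+C_n\|\bar u\|_2^4,\qquad
\Psi=\frac\theta2E^2+O(1+E^{3/2}).
\]
For $n$ large this gives $\Psi'\le-\Psi/C+C+C\|\bar u\|_2^4$, and an absorbing set
follows.
\end{proof}

\subsection{A Uniform Oscillation Bound}

Let $u$ be a trajectory in $\cA$, defined for all $t\in\R$. Set
$h=\partial_x^{-1}u+b(y,t)$, where
\[
b_t-\kappa b_{yy}+b_{yyyy}=-\tfrac12\overline{u^2}.
\]
We choose the solution whose nonzero Fourier modes are bounded on $\R$; these are
given by Duhamel's formula from $t=-\infty$. Then $h$ solves \eqref{height}. With a
constant $C_L$ that depends on the periods but not on the trajectory,
\begin{equation}\label{CL}
|h-\langle h\rangle|\le C_L,\qquad
-C_L\le\frac d{dt}\langle h\rangle\le0 .
\end{equation}
We regard $h$ as a periodic function on $\R^2\times\R$. Its running minimum
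\[
m(t)=\inf_{s\le t}\ \min_{x,y}h(x,y,s)
\]
is nonincreasing, and $|m(t)-\langle h\rangle(t)|\le C_L$.

For $A\ge1$ and $Z=(x,y,t)$, let $H_A(Z)=h(Z)-m(t)+A\ge A$. With $H=H_A(Z)$ and the
exponent $\ve$ of Theorem \ref{compact}, define
\[
Q_A(Z)=\big\{|x'-x|\le H^{(1+\ve)/2},\ \ |y'-y|\le\sqrt\kappa\,H^{\ve/2},\ \
0\le t-t'\le H^\ve\big\}
\]
and
\[
\Theta(A)=\sup_Z\ \sup_{Z'\in Q_A(Z)}\frac{|h(Z')-h(Z)|}{H_A(Z)} .
\]

\begin{theorem}\label{osc}
There is $A_0=A_0(\kappa,\delta)$ such that $\Theta(A_0)\le1$ for all periods and
all trajectories in $\cA$.
\end{theorem}

\begin{proof}
\textbf{Step 1: $\Theta(A)\le1$ implies polynomial growth.}
Fix $Z_0$, and let $G=h-m(t_0)+A$ for $t\le t_0$. There $G\ge H_A\ge A$. We move
along a line in one of the directions $\pm x$, $\pm y$, $-t$, measuring $y$ in units
of $\sqrt\kappa$. Let $a$ be $(1+\ve)/2$, $\ve/2$ or $\ve$ accordingly, so that
$0<a<1$.

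A step of length at most $H_A^a$ increases $G$ by at most $H_A$. So a full step, of
length $H_A^a\ge1$, increases $G^a$ by at most $aG^{a-1}H_A\le H_A^a$. A final
partial step at most doubles $G$. For two points at distance $\ell$ on the line we
thus have
\begin{equation}\label{growth}
G(Z')\le2\big(G(Z)^a+\ell\big)^{1/a}.
\end{equation}

\medskip
\noindent\textbf{Step 2: For $A\ge A_0$, $\Theta(A)\le1$ implies $\Theta(A)\le\frac12$.}
Suppose that no such $A_0$ exists. Then there are periods, trajectories and numbers
$A_n\to\infty$ with $\Theta(A_n)\le1$, and points $Z_n$ at which the inner supremum
exceeds $\frac12$. Let $H_n=H_{A_n}(Z_n)\to\infty$ and $T_n=H_n^\ve$. With $G_n$
defined as in Step 1 for the point $Z_n$, set
\[
h_n(x,y,t)=H_n^{-1}\,G_n\big(x_n+\sqrt{H_nT_n}\,x,\ y_n+\sqrt{\kappa T_n}\,y,\
t_n+T_nt\big).
\]
These functions solve \eqref{rescaled} on $\overline\Omega$. They satisfy
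$h_n(0)=1$ and $\sup_{Q_1}|h_n-1|>\frac12$. Inequality \eqref{growth} is invariant
under this scaling. Using it in the three directions one after the other, we get
\[
0\le h_n\le C\big(1+|x|^{2/(1+\ve)}+|y|^{2/\ve}+|t|^{1/\ve}\big).
\]
By Theorem \ref{compact}, a subsequence converges locally uniformly on
$\overline\Omega$ to an entropy solution. By Theorem \ref{liouville} the limit is
constant, hence equal to $1$. This contradicts $\sup_{Q_1}|h_n-1|>\frac12$.

\medskip
\noindent\textbf{Step 3: Descent.}
Fix the periods and the trajectory. By \eqref{CL},
$|h(Z')-h(Z)|\le C_L(2+H_A(Z)^\ve)$ on $Q_A(Z)$. Hence $\Theta(2^kA_0)\le1$ for
large $k$. Moreover $H_{A/2}\ge H_A/2$ and $Q_{A/2}(Z)\subset Q_A(Z)$, so that
$\Theta(A/2)\le2\Theta(A)$. By Step 2, the bound $\Theta\le1$ passes from $2^kA_0$
to $2^{k-1}A_0$, and by induction to $A_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

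From now on $C$ depends only on $\kappa$ and $\delta$.

\medskip
\noindent\textbf{Step 1: The energy.}
Consider a trajectory in $\cA$, and let $T_0=A_0^\ve$. Given $t$, choose
$Z=(x,y,s)$ with $s\le t$ and $h(Z)\le m(t)+1$. Then
$A_0\le H_{A_0}(Z)\le A_0+1$, and $(x,y,s-T_0)\in Q_{A_0}(Z)$. Theorem \ref{osc}
gives
\[
m(t-T_0)\le h(x,y,s-T_0)\le m(t)+A_0+2 .
\]
So $m$ decreases at a bounded average rate. By \eqref{height} and \eqref{CL},
\begin{equation}\label{window}
\frac1\tau\int_0^\tau\langle u^2\rangle\,dt
=\frac2\tau\big(\langle h\rangle(0)-\langle h\rangle(\tau)\big)
\le C+\frac{C+4C_L}\tau ,
\end{equation}
uniformly over $\cA$.

An arbitrary solution approaches $\cA$ in $L^2$. For fixed $\tau$, the left side of
\eqref{window} is a uniformly continuous function of the initial datum on bounded
sets. Hence the upper limit, as $t\to\infty$, of the average of
$\langle u^2\rangle$ over $[t,t+\tau]$ obeys the bound \eqref{window}. Letting
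$\tau\to\infty$ gives \eqref{extensive} for $u^2$.

Since $2\langle|\nabla u|^2\rangle\le\langle u^2\rangle+\langle|\Delta u|^2\rangle$,
identity \eqref{energy} implies
\[
\frac d{dt}\langle u^2\rangle+\langle|\Delta u|^2\rangle\le\langle u^2\rangle .
\]
This gives the rest of \eqref{extensive}. By \eqref{window}, these bounds hold
uniformly over $\cA$.

\medskip
\noindent\textbf{Step 2: The upper bound on the dimension.}
Let $\phi_1,\dots,\phi_n\in H^2$ be orthonormal in $L^2_0$, and let
$\varrho=\sum\phi_i^2$. We obtain a Lieb--Thirring inequality with uniform constants
by Rumin's argument \cite{Ru}. Since $L_1,L_2\ge1$, at most
$CL_1L_2(1+\lambda^{1/2})$ frequencies satisfy $|\xi|^4\le\lambda$. By Bessel's
inequality, the corresponding parts of the $\phi_i$ have squares that sum to at most
$C(1+\lambda^{1/2})$ at each point. Therefore
\[
\sum_i\|\Delta\phi_i\|_2^2
\ge\int_\T\int_0^\infty\big(\sqrt\varrho-C(1+\lambda^{1/4})\big)_+^2\,d\lambda
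\ge\frac1C\int_\T\varrho^3-CL_1L_2 .
\]
We use $\int\varrho=n$ and Young's inequality to bound the trace of the linearized
operator:
\[
\sum_i\int\phi_i\big(-\cL\phi_i-(u\phi_i)_x\big)
\le-\frac12\sum_i\|\Delta\phi_i\|_2^2+\frac n2-\frac12\int u_x\varrho
\le-n+C\int_\T(1+u_x^2).
\]
Let $q_n$ be the upper limit as $\tau\to\infty$ of the supremum, over $\cA$ and over
time-dependent orthonormal families, of the average of this trace on $[0,\tau]$. By
Step 1, $q_n\le B-n$ for all $n$, with $B=CL_1L_2$.

The theorem of Constantin, Foias and Temam \cite[Section V.3]{Te} states that if
$q_n<0$, then
\[
\dim_F\cA\le n\max_{i\le n}\Big(1+\frac{(q_i)_+}{|q_n|}\Big).
\]
With $n=\lceil2B\rceil$ we obtain $\dim_F\cA\le2n\le CL_1L_2$.

\medskip
\noindent\textbf{Step 3: The lower bound on the dimension.}
The linearization at $u=0$ has growth rates $\xi_1^2-\kappa\xi_2^2-|\xi|^4$. They are
positive when
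\[
\tfrac14\le|\xi_1|\le\tfrac12,\qquad|\xi_2|\le\tfrac18(1+\kappa)^{-1/2}.
\]
For $L_1\ge8\pi$ this region contains at least $L_1L_2/C$ frequencies of $\T$. If the
linearization at an equilibrium has $n$ eigenvalues with positive real part, then
the attractor contains an $n$-dimensional local unstable manifold
\cite[Chapter 5]{BV}. Hence $\dim_H\cA\ge L_1L_2/C$, and \eqref{dimension} is
proved. \qed

\end{document}
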